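\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\val}{\mathrm{val}}
\newcommand{\ldc}{\mathrm{ldc}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}

\title{Locally Decodable Codes and the \\ Sliding Scale Conjecture for 2-CSPs}
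\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The two-query Sliding Scale Conjecture asserts that 2-CSPs over an alphabet of polynomial size are $\NP$-hard to approximate within a polynomial factor. It has been open since 1993. We show that proving it would also settle a major open problem in coding theory or in cryptography.

Suppose that the conjecture holds through a reduction for which satisfying assignments can be turned into good labelings in polynomial time. We prove that one of two things follows. Either there are locally decodable codes with a constant number of queries and with polynomial length and alphabet size, or an explicit construction turns every subexponentially secure one-way function into a public-key encryption scheme. Nothing else is assumed about the reduction, and its completeness may be any positive constant.

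For Label Cover reductions in which the input only decides which labels are allowed, as in parallel repetition, the second alternative can be replaced by the statement that $\NP$ has circuits of subexponential size. Thus, unless $\NP$ has such circuits, a proof of the Projection Games Conjecture of this kind implies that constant-query locally decodable codes of polynomial length exist.

Both results come from an agreement theorem that applies to every constraint graph.
\end{abstract}

\section{Introduction}

An instance $\Gamma$ of 2-CSP consists of a graph $G=(V,E)$, an alphabet $\Sigma$, and a constraint $C_e\subseteq\Sigma\times\Sigma$ for every edge $e$. Parallel edges are allowed, while loops and isolated vertices are not. The value of a labeling $\sigma\in\Sigma^V$ is the fraction of constraints it satisfies, and $\val(\Gamma)$ is the largest value of a labeling. The instance has \emph{size at most $N$} if $2|E|\le N$ and $|\Sigma|\le N$.

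The central question about large alphabets is whether $\val(\Gamma)$ is hard to approximate within $N^{\Omega(1)}$. This is the two-query case of the Sliding Scale Conjecture of Bellare, Goldwasser, Lund and Russell~\cite{BGLR93}. We use the following formulation.

\begin{conjecture}\label{conj:ssc}
There are constants $c,\delta\in(0,1]$ and a polynomial time reduction from Boolean circuits $\Phi$ of size $n$ to 2-CSP instances $\Gamma_\Phi$ with the following properties.
\begin{itemize}
\item (Completeness) From $\Phi$ and any satisfying assignment, a labeling of $\Gamma_\Phi$ with value at least $c$ can be computed in polynomial time.
\item (Soundness) If $\Phi$ is unsatisfiable, then $\val(\Gamma_\Phi)\le n^{-\delta}$.
\end{itemize}
\end{conjecture}

This differs from the usual statement in two ways. We allow $c<1$, which weakens it. We also ask for the labeling to be efficiently computable, as it is in every PCP construction we know.

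The published results are far from the conjecture. Polylogarithmic ratios are $\NP$-hard~\cite{MR10,DS14}, and parallel repetition gives $2^{(\log N)^{1-\varepsilon}}$ under quasipolynomial reductions~\cite{Raz98}. Smaller error is known with more queries~\cite{DFKRS11,DHK15}, or under exponential time hypotheses~\cite{Din16}. Dinur and Manurangsi~\cite{DM18} reached the almost optimal ratio $|V|^{1-o(1)}$ under ETH,\footnote{Refutations of ETH were announced in 2026; see~\cite{MHG26}. None of our results relies on ETH.} but their alphabet is superpolynomial in $|V|$, and they asked how far it can be reduced.

We show that a polynomial ratio with a polynomial alphabet has consequences well outside hardness of approximation. Say that \emph{short LDCs exist} if, for some constant $Q$ and infinitely many $K$, there is a $Q$-query locally decodable code for $K$-bit messages that tolerates a constant fraction of errors and has length and alphabet size $\poly(K)$. Whether they exist is a longstanding question in the theory of such codes~\cite{KT00}. A positive answer would give private information retrieval with constantly many servers and logarithmic communication. The best constructions, which use matching vectors, have superpolynomial length or alphabet size~\cite{Yek08,Efr12,DG16}.

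\begin{theorem}[Main Theorem]\label{thm:main}
If Conjecture~\ref{conj:ssc} holds, then at least one of the following is true.
\begin{enumerate}
\item[(a)] Short LDCs exist.
\item[(b)] Every subexponentially secure one-way function yields, through the explicit construction of Section~\ref{sec:pke}, a semantically secure public-key encryption scheme.
\end{enumerate}
\end{theorem}

The content of (b) lies in the construction. No way of basing public-key encryption on arbitrary one-way functions is known, even if they are exponentially secure, and black-box constructions are ruled out~\cite{IR89,BM09}. Ours is not black-box, because it feeds the circuit of a pseudorandom generator to the reduction. Its security proof does not involve codes. Their nonexistence is needed only for decryption to succeed.

\paragraph{Label Cover.} For a natural class of reductions, (b) can be replaced by a statement that is believed to be false. In a \emph{Label Cover} instance, each vertex $v$ has a nonempty set $A_v\subseteq\Sigma$ of allowed labels, and each edge $e=uv$ has two maps $\varphi_{e,u},\varphi_{e,v}:\Sigma\to\Sigma$. A labeling must use allowed labels, and it satisfies $e$ if $\varphi_{e,u}(\sigma_u)=\varphi_{e,v}(\sigma_v)$. This includes projection games, for which polynomial hardness is part of the Projection Games Conjecture~\cite{Mos15}.

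Call a reduction to Label Cover \emph{oblivious} if the graph, the alphabet and the maps depend only on the input size $n$. The input may affect the sets $A_v$ in any way. Parallel repetition and the reduction of~\cite{DM18} have this form once the clause--variable graph of the formula is fixed, since the negation signs only decide which partial assignments are allowed. Feige and Jozeph~\cite{FJ12} showed that gap 3-SAT remains $\NP$-hard on a fixed such graph.

\begin{theorem}\label{thm:oblivious}
Suppose that Conjecture~\ref{conj:ssc} holds through an oblivious reduction to Label Cover, even without the requirement that the labeling be efficiently computable. Then either short LDCs exist, or every language in $\NP$ has circuits of size $2^{O(n^\varepsilon)}$ for every $\varepsilon>0$.
\end{theorem}

We neither prove nor refute the conjecture. Theorem~\ref{thm:oblivious} does show that, if short LDCs do not exist and $\NP$ needs circuits of size $2^{n^{\Omega(1)}}$, then its oblivious Label Cover form is false.

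\paragraph{Related barriers.} Earlier obstacles to the conjecture concern one technique, derandomized parallel repetition~\cite{FK95,MRY16}. Theorem~\ref{thm:main} places no restriction on how the instance is built. The closest statement about codes that we know is due to Grigorescu, Kumar, Manohar and Mon~\cite{GKMM25}: a linear relaxed LDC with sufficiently small error is an LDC. Here no code or decoder is given to begin with, and nothing is linear.

\paragraph{Agreement tests.} An agreement theorem explains successful local views by a short list of global objects. Usually, as in~\cite{DM18}, the graph is chosen to make this possible. We need a statement for all graphs. We cut the graph into pieces and show that, unless short LDCs exist, the labelings of each piece fall into only $2^{N^{\varepsilon}}$ classes. Labelings in one class are interchangeable for the purpose of reaching value $N^{-\varepsilon}$.

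\paragraph{Organization of the Paper.} Section~\ref{sec:overview} outlines the argument and Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:agreement} proves the agreement theorem, and Section~\ref{sec:far} builds the tests to which it is applied. Theorems~\ref{thm:oblivious} and~\ref{thm:main} are proved in Sections~\ref{sec:oblivious} and~\ref{sec:pke}. Section~\ref{sec:conclusion} lists open questions.

\section{Proof Overview}\label{sec:overview}

\subsection{Labels Can Be Read from a Distance}

Consider a Label Cover instance and a labeling that satisfies all edges. Reveal, one at a time, the agreed values on $D$ random edges at a vertex $u$. At first there are at most $N$ candidates for the label of $u$, and at the end at least one remains. So a typical step shrinks the candidate set by a factor of only about $N^{1/D}$. This means that a random candidate predicts the value on a fresh edge with probability about $N^{-1/D}$.

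The $D$ values can themselves be predicted from the neighbors of the neighbors, and so on, with a larger $D$ at each deeper level. After a constant number of levels, we can predict agreed values with probability $N^{-\varepsilon}$ from a constant number of labels at the ends of random walks. For general constraints there is no agreed value. We instead let the two endpoints of an edge take turns fitting a distribution over labels to samples of each other's distributions.

The number of queries is constant because $\log|\Sigma|$ is within a constant factor of the logarithm of the error. This is where the polynomial alphabet is used.

\subsection{Many Behaviors Give a Code}

We split the graph into pieces in which a walk of constant length has density at most $N^\varepsilon$ with respect to the stationary distribution. The predictors then give polynomially many local tests whose queries are well spread.

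Suppose that, by choosing the labeling, we can independently make each of $d$ tests accept or reject. Then labelings encode $d$ bits that can be read locally. The queries may still be concentrated on an $N^{-\varepsilon}$ fraction of the vertices. We repair this by storing each message bit in a random group of tests, and obtain an LDC for about $d/N^{2\varepsilon}$ bits. Hence, without short LDCs, $d$ is small, and a VC-dimension argument leaves few possible behaviors.

\subsection{Using Few Classes}

For an oblivious reduction, the classes do not depend on the input. A circuit can try all of them, and a linear program checks each one against the allowed labels.

For a general reduction, we apply it to a statement with $2^m$ witnesses, far more than there are classes. A sender and a receiver who know different witnesses can then find labelings in the same class, and so they share information about a good labeling. An eavesdropper cannot tell the statement from a false one, for which there is no good labeling. The shared information is therefore a secret.

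\section{Preliminaries}\label{sec:prelim}

Logarithms are to base 2 unless a base is shown. Throughout, $s\ge2$ is an integer constant, $N$ is sufficiently large, and
\[
M=N^{1/s},\qquad T=(2s-1)^2 .
\]
After increasing $N$ by a constant factor, we may assume that it is a power of $2^{4s^2}$. Asymptotic notation may hide dependence on $s$ and on other constants.

\begin{definition}
A \emph{$Q$-query LDC} is a map from $\{0,1\}^K$ to $\Sigma^{n}$ together with a nonadaptive randomized decoder. Given an index $k$ and a word that differs from the encoding of $a$ in at most a $1/(200Q)$ fraction of positions, the decoder reads at most $Q$ symbols and outputs $a_k$ with probability at least $2/3$. Let $\ldc_Q(N)$ be the largest $K$ achievable with $n\le14N$ and $|\Sigma|\le N$.
\end{definition}

If short LDCs do not exist, then $\ldc_Q(N)=N^{o(1)}$ for every $Q$.

We use two standard groups of facts. First, a sum $X$ of independent $[0,1]$-valued random variables satisfies $\Pr[X\le\EX X/2]\le e^{-\EX X/8}$, and $\Pr[X\ge R]\le2^{-R}$ for $R\ge6\EX X$. Second, if $\mu^*$ maximizes the Shannon entropy $\Ent$ over a polytope of distributions that contains $\mu$, then
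\begin{equation}\label{eq:entropy}
\KL(\mu\|\mu^*)\le\Ent(\mu^*)-\Ent(\mu),\qquad
\Pr_{\alpha\sim\mu}[\mu(\alpha)>M\mu^*(\alpha)]\le\frac{\KL(\mu\|\mu^*)+1}{\log M}.
\end{equation}
The first inequality is Csisz\'ar's~\cite{Csi75}. The second is Markov's inequality, since the negative part of $\log(\mu/\mu^*)$ has mean at most 1 under $\mu$.

\subsection{Well-Spread Pieces}

Let $H$ be a graph without isolated vertices. We write $\pi(v)=\deg_H(v)/(2|E(H)|)$, and $p_t(u,w)$ for the probability that a $t$-step random walk from $u$ ends at $w$. A \emph{dart} is an edge with a chosen endpoint. Picking $u\sim\pi$ and a uniform edge at $u$ gives a uniform dart, and so does switching to the other endpoint.

\begin{definition}
A vertex $w$ is \emph{$t$-heavy for $u$} if $p_t(u,w)>M\pi(w)$. The graph $H$ is \emph{well-spread} if, for every $u$ and $t\in\{T-1,T\}$, a $t$-step walk from $u$ ends at a $t$-heavy vertex with probability at most $1/\log N$.
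\end{definition}

\begin{lemma}[Decomposition]\label{lem:decomp}
Given a graph with $2|E|\le N$, one can deterministically find in polynomial time edge-disjoint well-spread subgraphs, called \emph{pieces}, that cover all but at most $|E|/s$ edges. If $\load(v)$ is the number of pieces containing $v$, then
\[
\sum_{uv\in E}(\load(u)+\load(v))\le2sM|E| .
\]
\end{lemma}

The proof is in Appendix~\ref{app:decomp}. The bound on the loads lets us combine solutions of different pieces.

\begin{lemma}[Gluing]\label{lem:glue}
Let $\gamma>0$ be a constant. Suppose that each piece has a random labeling, and that at least $\gamma|E|$ edges are each satisfied with probability at least $p$ by the labeling of their own piece. Then $\val(\Gamma)\ge p/M^3$.
\end{lemma}

\begin{proof}
Each vertex that lies in some piece independently picks one of its pieces and takes its label from there. At most $\gamma|E|/2$ edges have $\load(u)+\load(v)>4sM/\gamma$. For any other edge in a piece, both endpoints pick that piece with probability at least $(\gamma/2sM)^2$. The expected value is therefore at least $\gamma^3p/(8s^2M^2)\ge p/M^3$.
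\end{proof}

\section{The Main Agreement Theorem}\label{sec:agreement}

\begin{definition}
A \emph{far test} at a vertex $u$ of $H$ is a randomized procedure with a constant number of query slots. It chooses its queries independently of the labeling $\sigma$, reads the labels there, and outputs a number in $[0,1]$. Each slot has a fixed length $t\in\{T-1,T\}$, and it reads any given vertex $w$ with probability at most $p_t(u,w)$. A slot may be left unused. For a test $\psi$, let $\psi(\sigma)$ denote its expected output.
\end{definition}

\begin{theorem}\label{thm:agreement}
For all constants $C,Q_0$ and $\Delta\in(0,1)$ there is a constant $Q$ for which the following holds. Let $H$ be well-spread with $2|E(H)|\le N$, let $|\Sigma|\le N$, and fix at most $N^C$ far tests with at most $Q_0$ slots each. Then $\Sigma^{V(H)}$ can be partitioned into at most
\[
2^{M^3(\ldc_Q(N)+1)}
\]
classes such that $|\psi(\sigma)-\psi(\sigma')|\le\Delta$ for each of the tests $\psi$ and all $\sigma,\sigma'$ in the same class.
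\end{theorem}

In particular, if short LDCs do not exist, there are at most $2^{M^4}$ classes.

To set up the proof, let $X$ be the set of pairs $(\psi,\vartheta)$, where $\psi$ is a test and $\vartheta\in[0,1]$ is a multiple of $\Delta/2$. Thus $|X|<N^{C+1}$. Each labeling defines a partial function on $X$:
\[
f_\sigma(\psi,\vartheta)=
\begin{cases}
0&\text{if }\psi(\sigma)\le\vartheta,\\
1&\text{if }\psi(\sigma)\ge\vartheta+\Delta/2,\\
\text{undefined}&\text{otherwise.}
\end{cases}
\]
A family of partial functions \emph{shatters} $S\subseteq X$ if every function $S\to\{0,1\}$ is the restriction of one of its members. Let $d$ be the size of a largest set shattered by the functions $f_\sigma$. Put $Q=\lceil16/\Delta^2\rceil Q_0$.

\subsection{From Shattering to Codes}

Shattering was used to obtain LDCs by Bri\"et, Dvir and Gopi~\cite{BDG19}, and the passage from smooth queries to error tolerance is due to Katz and Trevisan~\cite{KT00}.

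\begin{lemma}\label{lem:shatter}
$d<M^2(\ldc_Q(N)+1)$.
\end{lemma}

\begin{proof}
Assume that $K=\lfloor d/M^2\rfloor\ge1$. We build a $Q$-query LDC for $K$ bits. Let $(\psi_i,\vartheta_i)_{i\in[d]}$ be shattered, and for each $b\in\{0,1\}^d$ fix a labeling $\sigma^b$ that realizes $b$.

The $i$th \emph{basic decoder} runs $\psi_i$ independently $\lceil16/\Delta^2\rceil$ times and compares the average with $\vartheta_i+\Delta/4$. By Chebyshev's inequality it recovers $b_i$ from $\sigma^b$ with probability at least $3/4$. We make it give up, before reading anything, if a slot of length $t$ selects a $t$-heavy vertex. This happens with probability at most $Q/\log N$. Let $Q\,q_i(w)$ be its expected number of queries to $w$. Then $q_i(w)\le M\pi(w)$ and $\sum_wq_i(w)\le1$. Let $\bar q$ be the average of $q_1,\dots,q_d$.

Assign each $i$ independently to one of $K$ groups, uniformly at random. The expected group size is $g=d/K\ge M^2$. Apply the Chernoff bounds to the group sizes and to the variables $q_i(w)/(M\pi(w))\in[0,1]$. For each group $I$ and vertex $w$,
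\[
|I|\ge g/2\qquad\text{and}\qquad\sum_{i\in I}q_i(w)\le6g\,\bar q(w)+M^2\pi(w)/2
\]
hold except with probability $2^{-\Omega(M)}$. There are only polynomially many such events, so we can fix groups $I_1,\dots,I_K$ for which all of them hold. The average of $q_i(w)$ over any group is then at most $r(w):=12\bar q(w)+\pi(w)$, and $\sum_wr(w)\le13$.

To encode $a\in\{0,1\}^K$, set $b_i=a_k$ for all $i\in I_k$, and write $\lceil Nr(w)\rceil$ copies of each label $\sigma^b_w$. The length is at most $14N$. To decode $a_k$, run the basic decoder of a uniform $i\in I_k$, reading a uniform copy for each query. Every position receives at most $Q/N$ queries in expectation. So a corrupted position is read with probability at most $14/200$. The decoder succeeds with probability at least $3/4-Q/\log N-0.07\ge2/3$.
\end{proof}

\subsection{From Small Dimension to Few Classes}

The next lemma is due to Alon, Hanneke, Holzman and Moran~\cite{AHHM21}. We include its short proof.

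\begin{lemma}\label{lem:disamb}
If a family of partial functions on $X$ shatters no set of size larger than $d$, then there is a set of at most $2^{d\log^2(|X|+1)}$ total functions that contains an extension of each member.
\end{lemma}

\begin{proof}
Let $\sh(\cF)$ be the number of sets shattered by a family $\cF$, and let $\cF_{x,b}=\{f\in\cF:f(x)=b\}$. A set shattered by $\cF_{x,b}$ does not contain $x$. If both $\cF_{x,0}$ and $\cF_{x,1}$ shatter $S$, then $\cF$ shatters $S$ and $S\cup\{x\}$. Hence $\sh(\cF)\ge\sh(\cF_{x,0})+\sh(\cF_{x,1})$.

To extend $f$, start with the whole family $\cF$ and scan $X$ in a fixed order. At $x$, guess the bit $b$ that maximizes $\sh(\cF_{x,b})$, breaking ties in favor of 0. If $f(x)=1-b$, output $1-b$ and replace $\cF$ by $\cF_{x,1-b}$. Otherwise output $b$. Each replacement at least halves $\sh(\cF)$, which starts at no more than $(|X|+1)^d$ and stays positive because $f\in\cF$. So there are at most $d\log(|X|+1)$ replacements, and their positions determine the output.
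\end{proof}

\subsection{Putting Things Together: Proof of Theorem~\ref{thm:agreement}}

\begin{proof}
Classify $\sigma$ by the extension of $f_\sigma$ given by Lemma~\ref{lem:disamb}. By Lemma~\ref{lem:shatter}, the number of classes is at most $2^{O(d\log^2N)}\le2^{M^3(\ldc_Q(N)+1)}$. Suppose that $\psi(\sigma')>\psi(\sigma)+\Delta$, and let $\vartheta$ be the least multiple of $\Delta/2$ that is at least $\psi(\sigma)$. Then $f_\sigma(\psi,\vartheta)=0$ and $f_{\sigma'}(\psi,\vartheta)=1$, so the two labelings are in different classes.
\end{proof}

\section{Reading Labels from a Distance}\label{sec:far}

Fix an instance of size at most $N$ and a piece $H$. In this section all edges are edges of $H$, and $\val_H(\sigma)$ is the fraction of them that $\sigma$ satisfies. Both constructions use the telescoping bound for Bayesian prediction under logarithmic loss; see~\cite{CL06}.

\subsection{Label Cover}

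If $\sigma\in\Sigma^V$ satisfies the equation on $e=uv$, let $y_e=\varphi_{e,u}(\sigma_u)=\varphi_{e,v}(\sigma_v)$ be the agreed value.

\begin{lemma}\label{lem:lc}
There are far tests $\psi_{e,y}$, for $e\in E(H)$ and $y\in\Sigma$, that do not depend on the sets $A_v$ and have the following properties for every $\sigma\in\Sigma^V$.
\begin{itemize}
\item For every edge $e$, $\sum_y\psi_{e,y}(\sigma)\le M$.
\item All satisfied edges, with at most $|E(H)|/s$ exceptions, have $\psi_{e,y_e}(\sigma)\ge3/4$.
\end{itemize}
Their number of slots depends only on $s$.
\end{lemma}

\begin{proof}
Put $\varepsilon_T=1/(8s^2)$, $\varepsilon_{j-1}=\varepsilon_j^2/8$ and $D_j=2/\varepsilon_j$. For each dart $(e,u)$ we define a random distribution $P_j(e,u)$ on $\Sigma$. The distribution $P_0(e,u)$ is the point mass on $\varphi_{e,u}(\sigma_u)$.

For $j\ge1$, pick $\ell$ uniformly from $\{0,\dots,D_j-1\}$ and pick independent uniform edges $e_i=uu_i$ at $u$, for $i\in[\ell]$. Independently compute $P^{(i)}=P_{j-1}(e_i,u_i)$. With these fixed, $P_j(e,u)$ is the output distribution of the following experiment.
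\begin{enumerate}
\item Choose a uniform subset $I\subseteq[\ell]$, and draw $z_i\sim P^{(i)}$ independently for $i\in I$.
\item Choose $a$ uniformly among the labels in $\Sigma$ with $\varphi_{e_i,u}(a)=z_i$ for all $i\in I$. If there is none, choose a fixed label.
\item Output $\varphi_{e,u}(a)$.
\end{enumerate}
Computing $P_T(e,u)$ reads at most $\prod_jD_j$ labels, each at the end of a $T$-step random walk from $u$.

The \emph{loss} of $P_j(e,u)$ is the logarithm of the inverse of the probability it gives to $y_e$ if $e$ is satisfied, and is 0 otherwise. Let $\Lambda_j$ be the expected loss for a uniform dart. We show by induction that $\Lambda_j\le\varepsilon_j\log N$, starting from $\Lambda_0=0$.

Condition on $u$. We may draw $D_j$ independent edges $e_1,e_2,\dots$ at $u$ and take $e=e_{\ell+1}$. Let $W_i$ be the set of labels $a$ with $\varphi_{e_k,u}(a)=y_{e_k}$ for all satisfied $e_k$ with $k\le i$. These sets are nested and contain $\sigma_u$. If $e$ is satisfied, then $P_j(e,u)$ gives $y_e$ probability at least
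\[
2^{-\ell}\cdot\prod_{i\le\ell:\ e_i\text{ satisfied}}P^{(i)}(y_{e_i})\cdot\frac{|W_{\ell+1}|}{|W_\ell|}.
\]
The terms $\log(|W_\ell|/|W_{\ell+1}|)$ are nonnegative and sum to at most $\log N$. Each $(e_i,u_i)$ is a uniform dart. Therefore
\[
\Lambda_j\le D_j+D_j\Lambda_{j-1}+\frac{\log N}{D_j}\le D_j+\frac34\varepsilon_j\log N\le\varepsilon_j\log N .
\]

Now fix one endpoint $u$ of each edge $e$. Let $\psi_{e,y}$ output 1 if $P_T(e,u)$ gives $y$ probability at least $1/M$, and 0 otherwise. The first property is immediate. For a uniform edge, the expected loss is at most $2\Lambda_T\le(\log M)/(4s)$. So the loss exceeds $\log M$ with probability at most $1/(4s)$. A second use of Markov's inequality gives the second property.
\end{proof}

\subsection{General Constraints}

A \emph{mixed label} is a distribution on $\Sigma$.

\begin{lemma}\label{lem:general}
There is a constant $C$, depending only on $s$, for which the following can be constructed in polynomial time: a list $\cK(v)$ of at most $N^C$ mixed labels for each vertex $v$, a \emph{gain} $g_e:\cK(u)\times\cK(v)\to[0,1]$ for each edge $e=uv$, and a randomized procedure for each $v$ that reads $\sigma$ and outputs $K_\sigma(v)\in\cK(v)$. They have these properties.
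\begin{enumerate}
\item[(i)] Labels drawn independently from $\alpha$ and $\alpha'$ satisfy $e$ with probability at least $g_e(\alpha,\alpha')/M$.
\item[(ii)] The procedure for $v$ makes the queries of a far test at $v$ with at most $C$ slots. Its output distribution is computable from $\sigma$ in polynomial time.
\item[(iii)] For a uniform edge $e=uv$ and independent runs, $\EX[g_e(K_\sigma(u),K_\sigma(v))]\ge\val_H(\sigma)-3/s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_e(a,b)$ be 1 if the labels $a,b$ satisfy $e$, and $1/M$ otherwise. Extend $F_e$ bilinearly to mixed labels. We list its two arguments in whichever order is convenient. Put $C_{-1}=C_0=1$, and for $j\ge1$ put
\[
D_j=s^2TC_{j-2},\qquad C_j=D_j(C_{j-1}+1).
\]
Let $\cK_{-1}(v)$ and $\cK_0(v)$ list the point masses, and let $K_{-1}(v)=K_0(v)$ be the point mass on $\sigma_v$.

For $j\ge1$, the list $\cK_j(v)$ has one entry for each sequence $(e_i,\alpha_i)_{i\le\ell}$ with $0\le\ell<D_j$, where $e_i=vu_i$ and $\alpha_i\in\cK_{j-1}(u_i)$. This entry is the mixture of the entries $\alpha\in\cK_{j-2}(v)$ with weights proportional to
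\[
\prod_{i\le\ell}F_{e_i}(\alpha,\alpha_i).
\]
By induction, $|\cK_j(v)|\le N^{C_j}$. To sample $K_j(v)$, pick $\ell$ uniformly, pick the edges $e_i$ independently and uniformly at $v$, and take independent samples $\alpha_i=K_{j-1}(u_i)$. This reads constantly many labels, each at the end of a $j$-step random walk from $v$.

For a uniform dart $(e,v)$ with $e=vu$, and independent samples, define
\[
\Lambda_j=\EX\bigl[-\log_MF_e(K_j(v),K_{j-1}(u))\bigr].
\]
Then $\Lambda_0=1-\val_H(\sigma)$. To bound $\Lambda_j$, condition on $v$ and draw $D_j$ independent pairs $(e_i,\alpha_i)$ as above. Let $Z_\ell$ be the average of $\prod_{i\le\ell}F_{e_i}(\alpha,\alpha_i)$ over $\alpha\in\cK_{j-2}(v)$. By bilinearity, the entry built from the first $\ell$ pairs has $F_{e_{\ell+1}}$-value $Z_{\ell+1}/Z_\ell$ against $\alpha_{\ell+1}$. Telescoping gives
\[
D_j\Lambda_j=\EX[-\log_MZ_{D_j}].
\]
For every $\alpha\in\cK_{j-2}(v)$ we have $Z_{D_j}\ge N^{-C_{j-2}}\prod_iF_{e_i}(\alpha,\alpha_i)$. Take $\alpha$ to be an independent sample of $K_{j-2}(v)$. Reversing the dart shows that each term $-\log_MF_{e_i}(\alpha,\alpha_i)$ has expectation $\Lambda_{j-1}$. Hence
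\[
\Lambda_j\le\Lambda_{j-1}+\frac{sC_{j-2}}{D_j}=\Lambda_{j-1}+\frac1{sT},
\qquad\text{so}\qquad
\Lambda_T\le1-\val_H(\sigma)+\frac1s .
\]

Let $K_\sigma(v)$ be the equal mixture of independent samples $K_T(v)$ and $K_{T-1}(v)$, and let $\cK(v)$ list all such mixtures. Define
\[
g_e=\lfloor s(1+\log_MF_e)\rfloor/s .
\]
If $g_e>0$, then $F_e\ge2/M$, so the edge is satisfied with probability at least $F_e-1/M\ge1/M$. This proves (i). All the procedures have only polynomially many possible runs, which gives (ii) for a large enough $C$. Finally, $F_e(K_\sigma(v),K_\sigma(u))\ge F_e(K_T(v),K_{T-1}(u))/4$. The expected gain is thus at least $1-\Lambda_T-\log_M4-1/s$, which proves (iii).
\end{proof}

\section{Proof of the Result for Oblivious Reductions}\label{sec:oblivious}

\begin{proof}[Proof of Theorem~\ref{thm:oblivious}]
Assume that short LDCs do not exist. Let $N=n^{O(1)}$ bound the size of the instances produced from circuits of size $n$. Take any constant $s\ge4/c$ large enough that $M^5<n^\delta$.

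The pieces and the tests of Lemma~\ref{lem:lc} depend only on $n$. Apply Theorem~\ref{thm:agreement} to each piece with $\Delta=1/4$, and choose a representative $\sigma^*$ from each of its at most $2^{M^4}$ classes. Each representative gives lists
\[
Y_e=\{y:\psi_{e,y}(\sigma^*)\ge1/2\},\qquad|Y_e|\le2M .
\]
All these lists are hardwired into our circuit.

Given $\Phi$, the circuit runs the reduction to obtain the sets $A_v$. For each piece $H$ and each of its representatives, it maximizes $\sum_{e\in E(H)}z_e$ over distributions $\mu_v$ on $A_v$, where
\[
z_e=\sum_{y\in Y_e}\min\Bigl\{\Pr_{a\sim\mu_u}[\varphi_{e,u}(a)=y],\ \Pr_{b\sim\mu_v}[\varphi_{e,v}(b)=y]\Bigr\}\le1
\qquad(e=uv).
\]
This is a linear program. The circuit keeps the best optimum for each piece, and accepts if these sum to at least $c|E|/2$.

\emph{Completeness.} Let $\sigma$ have value at least $c$. In each piece, use the representative of its class and the point masses on $\sigma_v$. A satisfied edge with $\psi_{e,y_e}(\sigma)\ge3/4$ has $y_e\in Y_e$, and so $z_e=1$. By Lemmas~\ref{lem:decomp} and~\ref{lem:lc}, there are at least $(c-2/s)|E|\ge c|E|/2$ such edges.

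\emph{Soundness.} If the circuit accepts, then at least $c|E|/4$ edges have $z_e\ge c/4$. Label each piece by independent samples from its distributions $\mu_v$. By Cauchy--Schwarz, each of these edges is satisfied with probability at least $z_e^2/|Y_e|\ge M^{-2}$. Lemma~\ref{lem:glue} gives $\val(\Gamma_\Phi)\ge M^{-5}>n^{-\delta}$, so $\Phi$ is satisfiable.

The circuit has size $2^{N^{4/s}}\poly(N)$. Since $s$ can be arbitrarily large, the theorem follows.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:pke}

Assume that Conjecture~\ref{conj:ssc} holds and that short LDCs do not exist. A subexponentially secure one-way function gives a constant $\beta\in(0,1)$ and a polynomial time generator $\Gen:\{0,1\}^\lambda\to\{0,1\}^{2\lambda}$ that circuits of size $2^{\lambda^\beta}$ distinguish from uniform with advantage at most $2^{-\lambda^\beta}$, for all large $\lambda$~\cite{HILL99}. We build a weak scheme for one bit and amplify it with the following result.

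\begin{theorem}[Holenstein and Renner~\cite{HR05}]\label{thm:hr}
Let $a,b\in(0,1)$ be constants with $a^2>b$. Suppose that a polynomial time public-key scheme decrypts a random bit correctly with probability at least $(1+a)/2$, and that no polynomial time adversary guesses the bit with probability more than $(1+b)/2$. Then it can be transformed into a semantically secure public-key encryption scheme.
\end{theorem}

Giving a statement a second, pseudorandom witness goes back to~\cite{FLS99}, and using a generator output as a public key is as in~\cite{GGSW13}. Hiding one choice of witness in a large batch is an idea from~\cite{BKPRV24}.

\subsection{The Scheme}

Let $m=\lfloor\lambda^{\beta/3}\rfloor$. The circuits $\Phi$ below have size between $\lambda$ and $\poly(\lambda)$. Let $N=\lambda^{O(1)}$ bound the size of $\Gamma_\Phi$. Choose a constant $s\ge1000/c$ such that, for large $\lambda$,
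\[
M^4\le\sqrt m\qquad\text{and}\qquad M^{11}<\lambda^\delta .
\]
Take $C$ from Lemma~\ref{lem:general}, and put $L=C\log N$, $J=4Cs^2$ and $\Delta=1/(sJ)$. We name the entries of each list $\cK(u)$ by distinct vectors in $\mathbb F_2^L$.

Fix a piece $H$. For each dart $(e,u)$ with $e=uv$, and each $\alpha'\in\cK(v)$, the procedure that outputs $g_e(K_\sigma(u),\alpha')$ is a far test. We apply Theorem~\ref{thm:agreement} to these tests. The labelings of $H$ fall into at most $2^{\sqrt m}$ classes, which are used only in the analysis.

Let $\cP_u(\sigma,\tau)$ be the polytope of distributions $\mu$ on $\cK(u)$ such that, for all these $e$ and $\alpha'$,
\[
\bigl|\EX_{\alpha\sim\mu}[g_e(\alpha,\alpha')]-\EX[g_e(K_\sigma(u),\alpha')]\bigr|\le\tau .
\]
It contains the distribution of $K_\sigma(u)$. Let $\mu_u(\sigma,\tau)$ be a point of this polytope whose entropy is within $2^{-2L-1}$ of the maximum. One can be computed deterministically in polynomial time by convex programming~\cite{GLS88}. By \eqref{eq:entropy} and Pinsker's inequality, it is within $2^{-L}$ of the true maximizer in every coordinate.

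\paragraph{Keys.} The secret key is a uniform seed $r$, and the public key is $\Gen(r)$.

\paragraph{Encryption of a bit $b$.}
\begin{enumerate}
\item Pick $i\in[m]$ uniformly. Pick uniform seeds $r_{j,z}$ for all $(j,z)\in[m]\times\{0,1\}$ except $(i,1)$, and set $y_{j,z}=\Gen(r_{j,z})$. Let $y_{i,1}$ be the public key, so that $r_{i,1}=r$.
\item Let $\Phi$ accept $(x,w_1,\dots,w_m)$, where $x\in\{0,1\}^m$, if $\Gen(w_j)=y_{j,x_j}$ for all $j$. Write $\sigma^x$ for the labeling of $\Gamma_\Phi$ computed from the witness $(x,r_{1,x_1},\dots,r_{m,x_m})$.
\item Decompose the graph of $\Gamma_\Phi$, and pick a piece $H$ with probability proportional to $|E(H)|$. Pick $x$ uniformly subject to $x_i=0$, and pick $\tau$ uniformly from $\{\Delta,2\Delta,\dots,J\Delta\}$. Write $\mu_u=\mu_u(\sigma^x,\tau)$.
\item A \emph{sample} is a triple $(u,\alpha,\ell)$ with $u\sim\pi$, $\alpha\sim\mu_u$ and $\ell=\min\{\lceil\log(1/\mu_u(\alpha))\rceil,L\}$. Draw $m^2$ independent samples, called the \emph{hint}, and one more \emph{secret sample} $(u,\alpha,\ell)$.\footnote{Sampling from rational distributions in bounded time adds an exponentially small error, which we ignore.}
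\item Pick a uniform function $h:\mathbb F_2^L\to\{0,1\}^{L+2\log M}$ and a uniform $\rho\in\mathbb F_2^L$. Let $\chi$ be the first $\ell+2\log M$ bits of $h(\alpha)$.
\end{enumerate}
The ciphertext consists of $i$, $y_{i,0}$, all seeds $r_{j,z}$ with $j\ne i$, the hint, the objects $H,\tau,u,\ell,h,\chi,\rho$, and the bit $b\oplus\langle\rho,\alpha\rangle$.

\paragraph{Decryption.} The receiver can compute $\sigma^{x'}$ for every $x'$ with $x'_i=1$. For each such $x'$, define the lists
\[
\cL^{x'}(u,\ell)=\bigl\{\alpha\in\cK(u):\mu_u(\sigma^{x'},\tau+\Delta)(\alpha)+2^{-L}\ge2^{-\ell}/M\bigr\}.
\]
They have size at most $2^{\ell+1}M$. Say that $x'$ \emph{misses} a sample $(u,\alpha,\ell)$ if $\alpha\notin\cL^{x'}(u,\ell)$. The receiver picks the first $x'$ that misses the fewest samples of the hint. It looks in $\cL^{x'}(u,\ell)$ for an entry $\alpha$ whose hash begins with $\chi$, and uses this entry to recover $b$.

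All three algorithms run in time $2^m\poly(\lambda)$.

\subsection{Correctness}

\begin{lemma}\label{lem:correct}
For large $\lambda$, decryption fails with probability at most $c/1000$.
\end{lemma}

\begin{proof}
The $2m$ seeds and the piece $H$ are independent of $(i,x)$, so we fix them. Partition $\{0,1\}^m$ according to the class of $\sigma^x$ on $H$. A uniform string lies in a part of size less than $2^{m-2\sqrt m}$ with probability at most $2^{-\sqrt m}$. On each remaining part, at most $2\sqrt m$ coordinates are constant. The pair $(i,x)$ is uniform conditioned on $x_i=0$, an event of probability $1/2$. So, except with probability $2(2^{-\sqrt m}+2/\sqrt m)=o(1)$, the part of $x$ contains some $x'$ with $x'_i=1$. Fix such $i,x,x'$.

Since $\sigma^x$ and $\sigma^{x'}$ are in the same class, for every $u$ and $\tau$ we have
\[
\cP_u(\sigma^x,\tau)\subseteq\cP_u(\sigma^{x'},\tau+\Delta)\subseteq\cP_u(\sigma^x,\tau+2\Delta).
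\]
Let $\mu^*$ maximize entropy over the middle polytope, and let $\eta_u(\tau)\in[0,L]$ be the maximum entropy over the first. By \eqref{eq:entropy},
\[
\KL(\mu_u\|\mu^*)\le\eta_u(\tau+2\Delta)-\eta_u(\tau)+1 .
\]
The average of the right side over $\tau$ telescopes to at most $2L/J+1$. By \eqref{eq:entropy} again, a sample has $\mu_u(\alpha)>M\mu^*(\alpha)$ with probability at most
\[
\frac{2L/J+2}{\log M}=\frac1{2s}+o(1).
\]
Any other sample lies in $\cL^{x'}(u,\ell)$. Indeed, this is automatic if $\ell=L$, and otherwise
\[
\mu_u(\sigma^{x'},\tau+\Delta)(\alpha)+2^{-L}\ge\mu^*(\alpha)\ge\mu_u(\alpha)/M\ge2^{-\ell}/M .
\]

For each $\tau$, apply Hoeffding's inequality and a union bound over the at most $2^m$ candidate strings. With probability $1-o(1)$, the hint estimates all their miss probabilities within $m^{-1/4}$. Hence the string chosen by the receiver misses the secret sample with probability at most $1/(2s)+o(1)$. Its list does not depend on $h$, so another entry of the list has hash beginning with $\chi$ with probability at most $2/M$. The total error is at most $1/(2s)+o(1)\le c/1000$.
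\end{proof}

\subsection{Security}

\begin{lemma}\label{lem:secure}
For large $\lambda$, every circuit of size $2^{m^2}$ that is given the public key and the encryption of a uniform bit guesses the bit wrongly with probability more than $c/100$.
\end{lemma}

\begin{proof}
Suppose otherwise. The last bit of the ciphertext is uniform and independent of the rest. Fixing it to its better value gives a circuit that predicts $\langle\rho,\alpha\rangle$ with error at most $c/100$.

Fix all inputs of this predictor except $\rho$. Call a vector $\alpha$ \emph{exposed} if the prediction equals $\langle\rho,\alpha\rangle$ for at least $3/4$ of all $\rho$. By Parseval's identity, at most four vectors are exposed. By Markov's inequality, the secret $\alpha$ is unexposed with probability at most $4c/100$.

\emph{The distinguisher.} It receives two strings, either both outputs of $\Gen$ or both uniform, and uses them as $y_{i,0}$ and $y_{i,1}$. It picks $i$, the other seeds and $h$, and computes $\Gamma_\Phi$ and its pieces. For each piece $H$, each $\tau$ and each possible hint, it forms the weights
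\[
w_u(\alpha)=\sum_{\ell=0}^L2^{-\ell}\cdot\mathbf 1\bigl[\alpha\text{ is exposed on input }(u,\ell,\chi)\text{ for some }\chi\bigr]
\qquad(\alpha\in\cK(u)).
\]
For each $\ell$ there are $2^\ell M^2$ strings $\chi$, so $\sum_\alpha w_u(\alpha)\le4(L+1)M^2\le M^3$. These weights define a random labeling of $H$. Independently for each $u$, choose $\alpha$ with probability $w_u(\alpha)/M^3$ and draw a label from it, using a fixed label with the leftover probability.

Call an edge \emph{served} if this labeling satisfies it with probability at least $M^{-8}$. Let $Z$ be the sum over pieces of the largest number of served edges, over all choices of $\tau$ and the hint. The distinguisher accepts if $Z\ge c|E|/16$. There are $N^{O(m^2)}$ possible hints, so its size is $2^{O(m^2\log\lambda)}=2^{o(\lambda^\beta)}$.

\emph{Uniform strings.} Except with probability $2^{1-\lambda}$, neither string is in the image of $\Gen$, and then $\Phi$ is unsatisfiable. In that case the distinguisher rejects, since otherwise Lemma~\ref{lem:glue} would give $\val(\Gamma_\Phi)\ge M^{-11}>\lambda^{-\delta}$.

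\emph{Outputs of $\Gen$.} The instance is now distributed as in encryption. For the analysis, draw $x$, and for each piece draw $\tau$ and a hint, as the sender would. Let $\xi_u$ be the probability that $\alpha\sim\mu_u$ is unexposed on the input formed from its own $\ell$ and $\chi$. If it is exposed, then $w_u(\alpha)\ge2^{-\ell}\ge\mu_u(\alpha)/2$. By Lemma~\ref{lem:general}(i), the random labeling satisfies $e=uv$ with probability at least $\Theta_e/(4M^7)$, where
\[
\Theta_e=\EX_{\alpha\sim\mu_u,\ \alpha'\sim\mu_v}[g_e(\alpha,\alpha')]-\xi_u-\xi_v\le1 .
\]

Let $e$ be uniform among the edges in pieces. Its piece and a random endpoint are distributed like the sender's $H$ and $u$, so $\EX[\xi_u+\xi_v]\le8c/100$. Next, replace $\alpha$ by $K_{\sigma^x}(u)$ and then $\alpha'$ by $K_{\sigma^x}(v)$. By the definition of the polytopes, this changes the expected gain by at most $2\tau\le2/s$. The labeling $\sigma^x$ satisfies at least a $c-1/s$ fraction of the edges in pieces. Lemma~\ref{lem:general}(iii) therefore gives
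\[
\EX[\Theta_e]\ge c-6/s-8c/100\ge c/2 .
\]
So $\Theta_e\ge c/4$ with probability at least $c/4$, and in that case $e$ is served. At least half of all edges lie in pieces, so $\EX[Z/|E|]\ge c/8$. As $Z\le|E|$, the distinguisher accepts with probability at least $c/16$.

Its advantage is at least $c/16-2^{1-\lambda}$. A hybrid argument over the two strings contradicts the security of $\Gen$.
\end{proof}

\subsection{Putting Things Together: Proof of Theorem~\ref{thm:main}}

\begin{proof}
Suppose that (a) fails. Given a security parameter $k$, use the least $\lambda$ with $2^m\ge k$. The scheme runs in time $\poly(k)$, and every polynomial in $k$ is eventually smaller than $2^{m^2}$. By Lemmas~\ref{lem:correct} and~\ref{lem:secure}, it meets the hypothesis of Theorem~\ref{thm:hr} with $a=1-c/500$ and $b=1-c/50$. Since $a^2\ge1-c/250>b$, we obtain (b).
\end{proof}

\section{Conclusion and Discussions}\label{sec:conclusion}

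Polynomial $\NP$-hardness for 2-CSPs, with an efficiently computable labeling, yields short LDCs or public-key encryption from subexponentially secure one-way functions. For oblivious reductions to Label Cover, it yields short LDCs unless $\NP$ has subexponential circuits. Several cases remain open.

The first is larger arity. Consider constraints on three variables indexed by $(x,y)$, $(y,z)$ and $(x,z)$. A walk that moves between the first and the third never forgets $x$, so its endpoint is not well spread. Does the Sliding Scale Conjecture for some constant arity have the same consequences?

Second, our argument needs constant completeness and says nothing about reductions of superpolynomial size. Polynomial hardness with completeness $N^{-\Omega(1)}$, or under subexponential reductions, may still be reachable without new codes.

Finally, we do not know a converse. Would short LDCs, perhaps with local testability added, imply the conjecture?

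\appendix

\section{Constructing Well-Spread Pieces}\label{app:decomp}

We prove Lemma~\ref{lem:decomp}. As in~\cite{ABS15}, the level sets of a walk that fails to spread reveal a small set with poor expansion. Put
\[
\theta=1/s,\qquad\omega=M^{1/(4s)},\qquad B_t=N\omega^{-t}.
\]
Then $B_{T-1}=M$ and $B_T\ge\sqrt M$. For a graph $H$ without isolated vertices and a starting vertex $u$, define
\[
f_t(w)=p_t(u,w)/\pi(w),\qquad U_t=\{f_t>B_t\},\qquad S_{u,t}=U_{t+1}\cup\{f_t>B_{t+1}/2\},
\]
where the last set is defined for $0\le t<T$. Each $f_t$ has mean 1 under $\pi$, so $\pi(S_{u,t})\le3/B_{t+1}$.

\subsection{The Algorithm}

Let $E'$ be the set of edges not yet placed in a piece. While $|E'|>|E|/s$, we extract a piece as follows. For nonempty $S\subseteq V$, let $e'(S)$ count the edges of $E'$ inside $S$, and put
\[
\vol(S)=\sum_{v\in S}\deg_G(v),\qquad\Psi(S)=e'(S)/\vol(S)^{1+\theta}.
\]
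Start with $S=V$, and let $H$ always be the graph that $E'$ induces on $S$. The \emph{candidates} are the sets $S\setminus\{v\}$ and, if $H$ has no isolated vertex, the sets $S_{u,t}$. As long as a nonempty candidate has a strictly larger $\Psi$, replace $S$ by it. Each replacement shrinks $S$, so this takes polynomial time. Deleting an isolated vertex increases $\Psi$, so the final $H$ has none. We output it as a piece.

\subsection{The Loads}

The final set satisfies $\Psi(S)\ge\Psi(V)$. Since $\vol(V)=2|E|\le N$,
\[
|E(H)|\ge\frac{|E|}s\left(\frac{\vol(S)}{2|E|}\right)^{1+\theta}\ge\frac{\vol(S)}{2sM}.
\]
Summing over the pieces gives $\sum_v\deg_G(v)\load(v)\le2sM|E|$, which is the required bound.

\subsection{The Pieces Are Well-Spread}

At termination, every candidate $S'$ satisfies
\[
e'(S')/|E(H)|\le(\vol(S')/\vol(S))^{1+\theta}.
\]
Taking $S'=S\setminus\{v\}$ shows that $\deg_H(v)/|E(H)|\ge\deg_G(v)/\vol(S)$. In other words, $\deg_G(v)/\vol(S)\le2\pi(v)$.

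Let $X\sim\pi$ and let $Y$ be a random neighbor of $X$. Taking $S'=S_{u,t}$ now gives
\begin{equation}\label{eq:sse}
\Pr[X,Y\in S_{u,t}]\le(2\pi(S_{u,t}))^{1+\theta}\le36B_{t+1}^{-1-\theta}.
\end{equation}
Let $a_t$ be the probability that the $t$-step walk from $u$ ends in $U_t$. We have $a_0=0$, because $1/\pi(u)\le N$. Also
\[
a_{t+1}=\EX\bigl[f_t(X)\,\mathbf 1[Y\in U_{t+1}]\bigr].
\]
We split this expectation into three cases.
\begin{itemize}
\item The case $X\in U_t$ contributes at most $a_t$.
\item The case $f_t(X)\le B_{t+1}/2$ contributes at most $B_{t+1}\pi(U_{t+1})/2\le a_{t+1}/2$.
\item In the remaining case, $f_t(X)\le B_t$, and only pairs with $X,Y\in S_{u,t}$ count. By \eqref{eq:sse}, the contribution is at most $36\omega B_{t+1}^{-\theta}\le36/\omega$.
\end{itemize}
Thus $a_{t+1}\le2a_t+72/\omega$, and so $a_t\le72\cdot2^T/\omega\le1/\log N$ for all $t\le T$. For $t\in\{T-1,T\}$ we have $B_t\le M$, so every $t$-heavy vertex lies in $U_t$. Hence $H$ is well-spread. \qed

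\end{document}
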